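\documentclass[11pt,a4paper]{article}
\usepackage{a4}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\par\noindent\emph{Proof.}\space}{\hfill $\Diamond$\medskip}

\newcommand{\chl}{\chi_\ell}
\newcommand{\E}{\mathbb{E}}

\title{List colouring powers and bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Noel (2013) asked whether the list chromatic number of a graph's square is bounded by a subquadratic function of the square's chromatic number. We answer this in the affirmative, with a saving in the exponent: $\chl(G^t)\le\chi(G^t)^{21/11+o(1)}$ for every even $t$. For odd $t\ge3$, we lower the known exponent from $3$ to $8/3+o(1)$.
The same method shows that bipartite graphs of maximum degree $d$ have list chromatic number $O(\sqrt d\log d)$, whereas earlier bounds towards a conjecture of Alon and Krivelevich (1998) were of order $d/\log d$.
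The proofs shrink the lists in rounds and count the conflicts that pass through bottlenecks.
\end{abstract}

\section{Introduction}\label{sec:intro}

The {\em $t$-th power} $G^t$ of a finite simple graph $G$ is obtained by joining every two distinct vertices whose distance in $G$ is at most $t$. The {\em list chromatic number} $\chl(G)$ is the least $k$ such that, whenever each vertex $v$ is given a list $L(v)$ of $k$ colours, $G$ has a proper colouring in which each vertex uses a colour from its list. How large can $\chl(G^t)$ be if the chromatic number $\chi(G^t)$ is at most $r$?

For $t=1$, there is no bound in terms of $r$ alone, as Erd\H{o}s, Rubin and Taylor~\cite{ERT80} showed with complete bipartite graphs.

For $t=2$, Kostochka and Woodall~\cite{KoWo01} conjectured that the two parameters always agree. This was refuted by Kim and Park~\cite{KiPa15}, and the analogue for each larger $t$ was refuted by Kim, Kwon and Park~\cite{KKP15} and by Kosar, Pet\v{r}\'i\v{c}kov\'a, Reiniger and Yeager~\cite{KPRY14}. Writing
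\begin{align*}
f_t(r) := \max\{\chl(G^t) : \chi(G^t)\le r\}\qquad(t\ge2),
\end{align*}
the examples in~\cite{KPRY14} show that $f_t(r)=\Omega(r\log r)$ for infinitely many $r$.

It is easy to see that $f_t(r)$ is finite. A ball of radius $\lfloor t/2\rfloor$ in $G$ is a clique of $G^t$, so it has at most $r$ vertices. Hence
\begin{align}\label{eqn:basic}
\chl(G^t)\le\Delta(G^t)+1\le
\begin{cases}
r^2&\text{if $t$ is even,}\\
r^3&\text{if $t\ge3$ is odd,}
\end{cases}
\end{align}
where $\Delta$ denotes the maximum degree, cf.~\cite{KPRY14}. Noel~\cite{Noe13} asked whether this greedy bound has the wrong order for squares, that is, whether $f_2(r)=o(r^2)$. We know of no earlier improvement to the order of either bound in~\eqref{eqn:basic}; see~\cite{VSN26} for a recent survey. Our main result settles Noel's question.

\begin{theorem}\label{thm:powers}
As $r\to\infty$, and uniformly in $t$,
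\begin{enumerate}
\item $f_t(r)=O(r^{21/11}\log^2r)$ if $t$ is even; and
\item $f_t(r)=O(r^{8/3}\log^2r)$ if $t\ge3$ is odd.
\end{enumerate}
\end{theorem}

The difficulty is to profit from a small chromatic number when the degree is bounded but the number of vertices is not. This is already a well-known obstacle for $t=1$ and $r=2$. Alon and Krivelevich~\cite{AlKr98} conjectured that bipartite graphs of maximum degree $d$ have list chromatic number $O(\log d)$. Johansson's theorem for triangle-free graphs~\cite{Joh96} gives $O(d/\log d)$, and Molloy~\cite{Mol19} brought the leading constant down to $1+o(1)$. To our knowledge, the best bound until now is that of Bradshaw, Mohar and Stacho~\cite{BMS24}, who obtained a leading constant just below $4/5$ for bipartite graphs. For $r$-colourable graphs there is a bound $O(d\log r/\log d)$, which also goes back to Johansson, cf.~\cite{BKNP22}, but it does not change the order of~\eqref{eqn:basic}. Our second result saves a power of $d$ in both settings, provided $r\le d^{1/2-\varepsilon}$.

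\begin{theorem}\label{thm:degree}
Let $G$ be a graph of maximum degree at most $d$, where $d\ge2$.
\begin{enumerate}
\item If $G$ is bipartite, then $\chl(G)=O(\sqrt d\log d)$.
\item If $\chi(G)\le r$, then $\chl(G)=O((rd)^{2/3}\log^2d)$.
\end{enumerate}
The implicit constants are absolute.
\end{theorem}

Our plan of proof loosely resembles an argument of Kang and Pirot~\cite{KaPi16}. To bound $\chi(G^t)$ when $G$ lacks certain cycles, they sorted the short paths of $G$ by the type of {\em bottleneck} they contain, showed by averaging that each type accounts for few paths, and passed the resulting sparsity to a probabilistic colouring theorem~\cite{AKS99}. Here no cycle is forbidden and the neighbourhoods of $G^t$ may be dense, so we have to create the sparsity ourselves, and our bottlenecks are defined differently. We restrict the lists of one batch of vertices at a time. A vertex that sees a fair share of the batch can afford to give up all the colours the batch uses. The other vertices are bottlenecks, and an averaging argument finds a batch in which nobody has many conflicts through them.

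Two ingredients are borrowed. Distributing the colours at random among the classes of a proper colouring is classical~\cite{ERT80,Alo92}. Colouring one side of a bipartite graph at random and completing the other side by the local lemma is an argument used by Alon, Cambie and Kang~\cite{ACK21}.

Theorem~\ref{thm:degree} is proved in Section~\ref{sec:degree}. Squares, which lie just beyond its reach, are treated in Section~\ref{sec:squares}, and Theorem~\ref{thm:powers} is deduced in Section~\ref{sec:conclusion}. Table~\ref{tab:summary} compares the old bounds with the new.

\begin{table}[ht]
\centering
\begin{tabular}{| l | c c c |}
\hline
 & examples & earlier bound & this paper\\
\hline
$f_t(r)$, $t$ even & $r\log r$ & $r^2$ & $r^{21/11}\log^2r$\\
$f_t(r)$, $t\ge3$ odd & $r\log r$ & $r^3$ & $r^{8/3}\log^2r$\\
bipartite, degree $d$ & $\log d$ & $d/\log d$ & $d^{1/2}\log d$\\
bounded $\chi$, degree $d$ & $\log d$ & $d/\log d$ & $d^{2/3}\log^2d$\\
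\hline
\end{tabular}
\caption{Bounds on the largest list chromatic number, up to constant factors.\label{tab:summary}}
\end{table}

\section{Upper bounds for graphs of small chromatic number}\label{sec:degree}

We use two standard tools, the Chernoff bound and the Lov\'asz local lemma. Logarithms are natural.

\begin{theorem}[cf.~{\cite[Thm.~1.1]{DuPa09}}]\label{thm:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,b]$. Then $\Pr(X<\E X/2)\le e^{-\E X/(8b)}$, and $\Pr(X>y)\le2^{-y/b}$ for all $y\ge6\,\E X$.
\end{theorem}

\begin{theorem}[cf.~{\cite[Cor.~5.1.2]{AlSp16}}]\label{thm:lll}
Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others. If $ep(D+1)\le1$, then with positive probability none of them occurs.
\end{theorem}

All of our proofs run in rounds. At the start of a round there is a non-empty set $R$ of {\em remaining} vertices. We choose a non-empty {\em batch} $C\subseteq R$ and {\em settle} it, which means that each $v\in C$ leaves $R$ and receives a {\em pool} $S(v)\subseteq L(v)$, from which its colour will eventually be drawn. Pools may shrink in later rounds but never grow. We stop when $R$ is empty. The next lemma provides the batches in this section.

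\begin{lemma}\label{lem:batch}
Let $R\ne\emptyset$ and $U$ be disjoint vertex sets in a graph of maximum degree at most $d$, and let $\theta>0$. Call $u\in U$ a {\em bottleneck} for a set $C\subseteq R$ if
\[
|N(u)\cap C|<\theta\,|N(u)\cap R|.
\]
Then every $C_0\subseteq R$ with $|C_0|\ge|R|/2$ has a non-empty subset $C$ in which each vertex is adjacent to at most $4\theta d$ bottlenecks for $C$.
\end{lemma}

\begin{proof}
Start with $C=C_0$. While some vertex of $C$ is adjacent to more than $4\theta d$ bottlenecks for the current set, remove it. Consider the edges $uv$ such that, at some moment, $u$ is a bottleneck and $v\in C$. As $C$ only shrinks, such a $v$ lies in $C$ at the first moment that $u$ is a bottleneck. The number of these edges is therefore at most $\sum_{u\in U}\theta|N(u)\cap R|\le\theta d|R|$. Each removed vertex is incident with more than $4\theta d$ of them, so at most $|R|/4$ vertices are removed.
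\end{proof}

We will also use the following observation, for $0<\theta\le1$.
\begin{itemize}
\item[$(*)$] If a non-increasing sequence of non-negative integers starts at a value at most $d$, then there are at most $1+\theta^{-1}\log d$ steps at which a positive term loses at least a $\theta$ fraction of its value.
\end{itemize}

The bipartite case shows the method in its simplest form.

\begin{proof}[Proof of Theorem~\ref{thm:degree}(1)]
Let $A$ and $B$ be the parts of $G$. We may assume that $d$ is large. Put
\[
k=\lceil50\sqrt d\log d\rceil,\qquad m=\lceil2\log d\rceil,\qquad\theta=\frac{\log d}{\sqrt d},\qquad s=4\theta d=4\sqrt d\log d,
\]
and let every list have size $k$. Only the vertices of $A$ will be settled, so initially $R=A$.

In each round, {\em mark} every colour independently with probability $2m/k$. Call $v\in R$ {\em good} if $L(v)$ contains at least $m$ marked colours and the original list of each neighbour of $v$ contains at most $12m$ marked colours. By Theorem~\ref{thm:chernoff}, $v$ fails to be good with probability at most $e^{-m/4}+d2^{-12m}\le1/2$. Fix a marking for which at least half of $R$ is good, and let $C$ be the set of good vertices given by Lemma~\ref{lem:batch} with $U=B$. Each $v\in C$ is settled with a pool of $m$ marked colours. Each $u\in B$ that has a neighbour in $C$ and is not a bottleneck deletes all marked colours from its list.

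Whenever $u$ deletes colours, it loses at most $12m$ of them, and $|N(u)\cap R|$ loses at least a $\theta$ fraction of its value. By $(*)$, $u$ loses at most $12m(1+\sqrt d)\le30\sqrt d\log d$ colours in all, so at the end its list has at least $5s$ colours. Moreover, the pool of any $v\in A$ is disjoint from the final lists of all its neighbours, except for the at most $s$ neighbours that were bottlenecks when $v$ was settled.

Now colour the vertices of $B$ independently and uniformly from their final lists. For the whole pool of $v\in A$ to appear on $N(v)$, its $m$ colours must be taken by $m$ distinct vertices among those at most $s$ neighbours. This has probability at most $s^m(5s)^{-m}\le d^{-3}$. The event is determined by the colours on $N(v)$, so it is mutually independent of all but at most $d^2$ of the other such events. By Theorem~\ref{thm:lll}, some colouring of $B$ leaves an available colour at every vertex of $A$.
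\end{proof}

When there are more than two colour classes, we settle every vertex and need a different final step. A {\em conflict} is a pair $(uv,c)$, where $uv$ is an edge and $c\in S(u)\cap S(v)$.

\begin{lemma}\label{lem:finish}
Let $d\ge2$, $h\ge2\log d+2$ and $m\ge8h$. Suppose that every vertex of a graph of maximum degree at most $d$ has a pool of at least $m/2$ colours. Suppose also that every conflict $(uv,c)$ is charged to $u$ or to $v$, so that no vertex is charged more than $m^2/(64h)$ conflicts. Then the graph can be properly coloured from the pools.
\end{lemma}

\begin{proof}
Let each vertex keep each colour of its pool with probability $q=8h/m$, all independently. Call $c$ {\em safe} at $v$ if $v$ keeps $c$ and, for every conflict $(uv,c)$ charged to $v$, the vertex $u$ does not keep $c$. If every vertex has a safe colour, then any choice of safe colours is a proper colouring.

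At most $m/4$ colours occur in more than $m/(16h)$ of the conflicts charged to $v$. Each of the other colours of $S(v)$, of which there are at least $m/4$, is safe at $v$ with probability at least $q(1-qm/(16h))=q/2$. These events are independent for different colours. So $v$ has no safe colour with probability at most $e^{-qm/8}=e^{-h}$. This event is determined by the choices made at $v$ and its neighbours, and Theorem~\ref{thm:lll} applies with $D=d^2$.
\end{proof}

Given $r$, $k$ and $m$ with $4rm\le k$, a {\em random $r$-marking} treats the colours independently, giving each colour at most one mark from $\{1,\dots,r\}$, each mark with probability $4m/k$. From now on we write
\[
\alpha=24m^2/k.
\]
Thus, in a set of at most $m$ colours, the expected number with any given mark is at most $\alpha/6$.

\begin{proof}[Proof of Theorem~\ref{thm:degree}(2)]
Fix a proper colouring $\varphi:V(G)\to\{1,\dots,r\}$ and put
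\[
h=\lceil10\log d\rceil,\qquad k=\lceil(rd)^{2/3}h^2\rceil,\qquad m=\lceil\sqrt{kh}\rceil,\qquad\theta=\frac{m^2}{256h\alpha d}=\frac{k}{6144hd}.
\]
Let every list have size $k$. We may assume that $d$ is large, and that $k\le d$, since otherwise we can colour greedily. Then $\theta\le1$ and $24h\le\alpha=O(h)$. As $k^{3/2}\ge rdh^3$, we have $\alpha rh/\theta=O(rdh^3/k)=O(\sqrt k)$, and so
\begin{align}\label{eqn:loss}
\alpha rh/\theta\le m/2.
\end{align}
In particular $\alpha r\le m/2$, which implies $4rm\le k$.

Initially $R=V(G)$. In each round, take a random $r$-marking, and for $v\in R$ let $T(v)$ be the set of colours in $L(v)$ with mark $\varphi(v)$. Call $v$ {\em good} if $|T(v)|\ge m$ and, for every settled neighbour $u$ of $v$, the pool $S(u)$ contains at most $\alpha$ colours of $T(v)$ and at most $\alpha r$ marked colours. By Theorem~\ref{thm:chernoff}, $v$ fails to be good with probability at most $e^{-m/2}+2d2^{-\alpha}\le1/2$. Fix a marking for which at least half of $R$ is good, and let $C$ be the set of good vertices given by Lemma~\ref{lem:batch} with $U=V(G)\setminus R$. Each $u\in U$ that has a neighbour in $C$ and is not a bottleneck deletes all marked colours from its pool. Each $v\in C$ is settled with a pool of $m$ colours from $T(v)$.

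By $(*)$ and~\eqref{eqn:loss}, every pool retains at least $m/2$ colours to the end. Neighbours settled in the same round have disjoint pools, because $\varphi$ is proper. Charge each conflict to the end that was settled later. If $(uv,c)$ is charged to $v$, then $u$ was a bottleneck when $v$ was settled. So $v$ is charged at most $4\theta d\alpha=m^2/(64h)$ conflicts, and Lemma~\ref{lem:finish} gives the desired colouring.
\end{proof}

\section{An upper bound for squares}\label{sec:squares}

When $d=r^2$, Theorem~\ref{thm:degree}(2) gives nothing beyond~\eqref{eqn:basic}. The reason is that $r$ marks allow pools of size at most $k/r$. If $k$ is well below $r^2$, then two such pools are expected to share much less than one colour, and so bounding the overlap edge by edge is too wasteful. In a square we can instead group the conflicts by the midpoint of a path of length $2$. These groups are large enough for concentration, at the price of working with three types of bottleneck.

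\begin{theorem}\label{thm:squares}
If $\chi(G^2)\le r$, where $r\ge2$, then $\chl(G^2)=O(r^{21/11}\log^2r)$.
\end{theorem}

\begin{proof}
By~\eqref{eqn:basic}, we may assume that $r$ is large. Fix a proper colouring $\varphi:V(G)\to\{1,\dots,r\}$ of $G^2$. We write $N[x]$ for the closed neighbourhood of $x$ in $G$. Note that $\varphi$ is injective on $N[x]$, so $|N[x]|\le r$, and that every edge of $G^2$ lies within some $N[x]$. Conflicts always refer to edges of $G^2$. Put
\[
h=\lceil10\log r\rceil,\quad k=\lceil r^{21/11}h^2\rceil,\quad m=\lceil r^{8/11}h^2\rceil,\quad g=\frac{m^2}{128h},\quad\theta=\frac{g}{8\alpha r^2}.
\]
Then $\alpha=\Theta(r^{-5/11}h^2)$, $g=\Theta(r^{16/11}h^3)$ and $\theta=\Theta(r^{-1/11}h)$. Hence for large $r$ we have $4rm\le k$, $\theta\le1$, $\alpha r\ge2h$, and
\begin{align}
\alpha rh/\theta^2&=\Theta(r^{8/11}h)\le m/2,\label{eqn:pay}\\
rh^2/\alpha&=\Theta(r^{16/11})\le g\le k/8.\label{eqn:late}
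\end{align}
Let every list have size $k$. We shall settle all the vertices so that every pool retains at least $m/2$ colours and every vertex is charged at most $2g$ conflicts.

Initially $R=V(G)$. For a vertex $x$ and a colour $c$, let $n_x(c)$ be the number of settled vertices in $N[x]$ whose current pool contains $c$. We maintain that every pool has at most $m$ colours and that, at the start of each round,
\begin{align}\label{eqn:invariant}
\sum_c\binom{n_x(c)}2\le\alpha r\,|N[x]\setminus R|\qquad\text{for every vertex $x$.}
\end{align}
This is trivially true before the first round. We now describe one round. Say that $c$ is {\em crowded at $x$} if $n_x(c)>\alpha r/h$, and that $c$ is {\em eligible} for $v\in R$ if $c\in L(v)$ and $c$ is not crowded at any $x\in N[v]$.

\begin{claim}\label{clm:eligible}
Every $v\in R$ has at least $k/2$ eligible colours.
\end{claim}

\begin{claimproof}
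Since $\alpha r/h\ge2$, a colour crowded at $x$ contributes at least $(\alpha r/h)^2/4$ to the sum in~\eqref{eqn:invariant}, and this sum is at most $\alpha r^2$. So at most $4h^2/\alpha$ colours are crowded at $x$. Altogether $v$ loses at most $4rh^2/\alpha\le k/2$ colours, by~\eqref{eqn:late}.
\end{claimproof}

Take a random $r$-marking, and for $v\in R$ let $T(v)$ be the set of colours eligible for $v$ that have mark $\varphi(v)$. A {\em hit} is a quadruple $(v,x,u,c)$ such that $v\in N[x]\cap R$, $u\in N[x]\setminus R$ and $c\in T(v)\cap S(u)$. Call $v\in R$ {\em good} if the following hold.
\begin{enumerate}
\item[(a)] $|T(v)|\ge m$.
\item[(b)] For all $x\in N[v]$, there are at most $\alpha r$ hits of the form $(v,x,\cdot,\cdot)$.
\item[(c)] For all $x\in N[v]$ and $u\in N[x]\setminus R$, there are at most $\max\{h,\alpha|N[x]\cap R|\}$ hits of the form $(\cdot,x,u,\cdot)$.
\item[(d)] For all $x\in N[v]$ and $u\in N[x]\setminus R$, at most $\alpha r$ colours of $S(u)$ are marked.
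\end{enumerate}

\begin{claim}\label{clm:good}
There is a marking for which at least half of $R$ is good.
\end{claim}

\begin{claimproof}
Each quantity above is a sum of independent contributions, one from each colour, so we can use Theorem~\ref{thm:chernoff}. By Claim~\ref{clm:eligible}, $\E|T(v)|\ge2m$, and so (a) fails with probability at most $e^{-m/4}$.

In (b), a colour $c$ contributes either $0$ or $n_x(c)$, and in the latter case it is eligible for $v$, so $n_x(c)\le\alpha r/h$. The mean is at most $\alpha r/6$. In (c), each colour of $S(u)$ contributes at most $1$, because $\varphi$ is injective on $N[x]$. The mean is at most $\alpha|N[x]\cap R|/6$. In (d), each colour contributes at most $1$ and the mean is at most $\alpha r/6$. Thus each single inequality in (b), (c) and (d) fails with probability at most $2^{-h}$.

It follows that $v$ fails to be good with probability at most $e^{-m/4}+3r^22^{-h}\le1/2$, and the claim follows by linearity of expectation.
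\end{claimproof}

Fix such a marking. For a vertex $u$ and a set $X$ of vertices, write
\[
w_X(u)=\sum_{x\in N[u]}|N[x]\cap X|.
\]
With respect to a set $C\subseteq R$, we call
\begin{itemize}
\item a vertex $x$ a {\em bottleneck of type~1} if $|N[x]\cap R|<h/\alpha$;
\item a vertex $x$ a {\em bottleneck of type~2} if $|N[x]\cap C|<\theta|N[x]\cap R|$; and
\item a settled vertex $u$ a {\em bottleneck of type~3} if $w_C(u)<\theta^2w_R(u)$.
\end{itemize}
A hit $(v,x,u,c)$ is {\em obstructed} if $v\in C$, $x$ is not of type~1, and either $x$ is of type~2 or $u$ is of type~3.

\begin{claim}\label{clm:batch}
There is a non-empty set $C$ of good vertices in which each vertex is the first entry of at most $g$ obstructed hits.
\end{claim}

\begin{claimproof}
Start with $C$ the set of all good vertices. While some $v\in C$ is the first entry of more than $g$ obstructed hits, remove it from $C$. The set $R$ and the set of hits do not change during this process, and a bottleneck of any type remains one. We bound the number of hits that are obstructed at some moment.

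First consider the hits $(v,x,u,c)$ such that, at some moment, $v\in C$ and $x$ is of type~2. At the first moment that $x$ is of type~2, fewer than $\theta|N[x]\cap R|$ vertices of $N[x]$ lie in $C$, and $v$ is one of them. By (b), the number of these hits is at most
\[
\sum_x\theta|N[x]\cap R|\cdot\alpha r\le\theta\alpha r^2|R|.
\]

Now let $(v,x,u,c)$ be any other hit that is ever obstructed. At the first moment that $u$ is of type~3, we have $v\in C$, and so $x$ is of neither type~1 nor type~2. Let $X_u$ be the set of vertices in $N[u]$ that are of neither of these two types at that moment. With $C$ as it is at that moment,
\[
\sum_{x\in X_u}|N[x]\cap R|\le\theta^{-1}w_C(u)<\theta\,w_R(u).
\]
For each $x\in X_u$, the set $N[x]$ meets $C$, so it contains a good vertex, and also $\alpha|N[x]\cap R|\ge h$. By (c), there are at most $\alpha|N[x]\cap R|$ hits of the form $(\cdot,x,u,\cdot)$. The number of hits of this second kind is therefore at most
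\[
\sum_u\alpha\theta\,w_R(u)\le\theta\alpha r^2|R|.
\]

In total, at most $2\theta\alpha r^2|R|=g|R|/4$ hits are ever obstructed. Each removed vertex is the first entry of more than $g$ of them, so at most $|R|/4$ vertices are removed. As we started with at least $|R|/2$ vertices, the final set is non-empty.
\end{claimproof}

We finish the round using the set $C$ from Claim~\ref{clm:batch}. Every previously settled vertex $u$ that has $w_C(u)>0$ and is not of type~3 deletes all marked colours from its pool. Every $v\in C$ is settled with a pool of $m$ colours from $T(v)$, which is possible by (a).

Let us check that~\eqref{eqn:invariant} is preserved. Its left side is the sum of $|S(u)\cap S(u')|$ over the unordered pairs of settled vertices in $N[x]$. Deleting colours does not increase it. Two vertices of $N[x]\cap C$ receive disjoint pools, since their colours carry different marks. By (b), each vertex of $N[x]\cap C$ adds at most $\alpha r$ through its pairs with previously settled vertices. So~\eqref{eqn:invariant} holds for the next round, and we may continue until $R$ is empty.

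\begin{claim}\label{clm:pools}
Every final pool has at least $m/2$ colours.
\end{claim}

\begin{claimproof}
Suppose that $u$ deletes colours in some round. As $w_C(u)>0$, there are a good vertex $v$ and a vertex $x$ with $u,v\in N[x]$. By (d), $u$ loses at most $\alpha r$ colours. As $u$ is not of type~3, $w_R(u)$ loses at least a $\theta^2$ fraction of its value when $C$ leaves $R$. Since $w_R(u)\le r^2$ throughout, $(*)$ shows that this happens in at most $1+\theta^{-2}\log(r^2)\le h/\theta^2$ rounds. The claim follows from~\eqref{eqn:pay}.
\end{claimproof}

\begin{claim}\label{clm:charge}
The conflicts between final pools can be charged to their ends so that every vertex is charged at most $2g$ of them.
\end{claim}

\begin{claimproof}
Let $(uv,c)$ be a conflict and choose $x$ with $u,v\in N[x]$. The vertices $u$ and $v$ were settled in different rounds, say $v$ later. In the round in which $v$ was settled, $(v,x,u,c)$ was a hit. In that round $u$ was of type~3, since otherwise it would have deleted $c$. Charge the conflict to $u$ if $x$ was of type~1 in that round, and to $v$ otherwise.

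In the latter case the hit was obstructed. By Claim~\ref{clm:batch}, each vertex is charged at most $g$ conflicts as the later end.

For the former case, fix $u$ and $x\in N[u]$. Once $x$ is of type~1, fewer than $h/\alpha$ vertices of $N[x]$ are left to be settled. So there are fewer than $h/\alpha$ rounds in which $x$ is of type~1 and the batch meets $N[x]$. By (c), each such round has at most $h$ hits of the form $(\cdot,x,u,\cdot)$. Summing over $x$ and using~\eqref{eqn:late}, we see that $u$ is charged at most $rh^2/\alpha\le g$ conflicts as the earlier end.
\end{claimproof}

Since $2g=m^2/(64h)$, Claims~\ref{clm:pools} and~\ref{clm:charge} allow us to apply Lemma~\ref{lem:finish} to $G^2$ with $d=r^2$. This shows that $\chl(G^2)\le k$.
\end{proof}

\section{Summary and conclusion}\label{sec:conclusion}

The bounds for all powers now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
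Suppose that $\chi(G^t)\le r$. If $t$ is even, then $G^t$ is the square of $G^{t/2}$, and Theorem~\ref{thm:squares} applies. If $t\ge3$ is odd, then $\Delta(G^t)\le r^3$ by~\eqref{eqn:basic}. Theorem~\ref{thm:degree}(2), applied to $G^t$ with $d=r^3$, gives $\chl(G^t)=O(r^{8/3}\log^2r)$.
\end{proof}

Our markings rely on a colour having the same name in every list. Some such feature is indispensable, because the bounds for bipartite graphs and for squares both fail for correspondence colouring. Bernshteyn~\cite{Ber16} showed that every graph of average degree $d$ has correspondence chromatic number $\Omega(d/\log d)$, which covers the bipartite case. For squares, let $q$ be a prime and define $G$ on $\mathbb F_q^2$ by joining $(a,b)$ to $(a',b')$ when $a\ne a'$ and $b+b'=aa'$. The first coordinate properly colours $G^2$. The graph $G$ is $(q-1)$-regular and has no $4$-cycle, so $G^2$ has minimum degree at least $(q-1)(q-2)$. Thus $\chi(G^2)\le q$, while the correspondence chromatic number of $G^2$ is $\Omega(q^2/\log q)$.

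Although Theorem~\ref{thm:powers} answers the question of whether $f_2(r)=o(r^2)$, it leaves the order of $f_2(r)$ undetermined, and we see no reason for $21/11$ to be the true exponent. Noel~\cite{Noe13} also asked whether $f_2(r)=O(r\log r)$, and this remains open. For odd $t$ we do not even know whether $f_t(r)=o(r^2)$. We expect at least the following.

\begin{conjecture}\label{conj:powers}
For every $t\ge2$, $f_t(r)=r^{1+o(1)}$ as $r\to\infty$.
\end{conjecture}

The conjecture of Alon and Krivelevich also remains open. The exponent $1/2$ in Theorem~\ref{thm:degree}(1) comes from balancing the $4\theta d$ bottlenecks allowed by Lemma~\ref{lem:batch} against the roughly $\theta^{-1}\log d$ rounds in which a vertex gives up colours. A natural next problem is to decide whether bipartite graphs of maximum degree $d$ have list chromatic number $O(d^{1/2-\varepsilon})$ for some $\varepsilon>0$.

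\end{document}
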